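\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\lvert #1 \rvert}
\newcommand{\Norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\argmin}{argmin}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

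\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\title{A Central Limit Theorem for Debiased M-Estimators\\ up to the Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how fast the dimension $p$ may grow if one wants root-$n$ confidence intervals for a linear functional of a population risk minimizer $\theta^*$, with no model for the labels and no sparsity. Our estimator solves the usual estimating equation with random complex weights and averages the solutions. For sub-Gaussian covariates of unknown law, a quadratic regularizer, and a convex loss that is analytic in a strip, it is asymptotically normal around $\theta^*$, with the classical sandwich variance, whenever $p\le cn/\log n$. For logistic regression this order is optimal: if $p\log n/n\to\infty$, no estimator attains any polynomial rate. For least squares, a studentized central limit theorem around $\theta^*$ holds in the proportional regime $p\le cn$. We also show that, for general convex losses, consistent estimation remains possible up to $p=n^{1+o(1)}$, and that this exponent cannot be increased.
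\end{abstract}

\section{Introduction}

Let $(x_i,y_i)$, $1\le i\le n$, be independent copies of a pair $(x,y)$ with $x\in\R^p$. An empirical-risk minimizer and its population counterpart are
\[
 \hat\theta=\argmin_{\theta\in\R^p}\Big\{\frac1n\sum_{i=1}^nL(y_i,x_i^\top\theta)+\rho(\theta)\Big\},
 \qquad
 \theta^*=\argmin_{\theta\in\R^p}\big\{\E L(y,x^\top\theta)+\rho(\theta)\big\}.
\]
The loss $L$ is convex in its second argument, and the regularizer $\rho$ is quadratic, possibly zero. In fixed dimension, $\sqrt n\,u^\top(\hat\theta-\theta^*)$ is asymptotically normal with the sandwich variance. This requires no model for $y$ given $x$; see Huber~\cite{Huber} and White~\cite{White}. How far $p$ may grow before such inference breaks down has been studied at least since Portnoy~\cite{Portnoy}, Mammen~\cite{Mammen} and He--Shao~\cite{HeShao}.

The obstacle is the bias. Louart~\cite{Louart} proved that, for $p=O(n)$, smooth uniformly convex losses and data satisfying a Poincar\'e inequality, $\sqrt n\,u^\top(\hat\theta-\E\hat\theta)$ is still asymptotically normal. However, $u^\top(\E\hat\theta-\theta^*)$ can be of order $p/n$, which dominates the fluctuations once $p\gg\sqrt n$. In the proportional regime, the bias vanishes or can be corrected when the regression model is correct or nearly so, often under further assumptions on the design; see El Karoui et al.~\cite{ElKaroui}, Cattaneo--Jansson--Newey~\cite{CJN} and Sur--Cand\`es~\cite{SurCandes}. For general data, Yaakoubi et al.~\cite{Yaakoubi} and Zhang et al.~\cite{Zhang} describe $\E\hat\theta$ by equations that involve the unknown law of $(x,y)$.

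Without a model, a second-order correction reaches dimensions of about $n^{2/3}$. This was shown by Chang--Kuchibhotla--Rinaldo~\cite{CKR} for least squares and by Lin et al.~\cite{Lin} for general estimating equations. Higher-order corrections go further for functionals with more structure; see Robins et al.~\cite{Robins} and Koltchinskii~\cite{Koltchinskii}. In particular, Chang--Kuchibhotla~\cite{CK} reach $p\log^2n=o(n)$ for least squares, where $\theta^*$ is a smooth function of the first two moments of the data.

This paper finds the optimal order of the dimension. We draw independent \emph{complex} weights $w_i$ with
\[
 \E w_i=1,\qquad \E w_i^k=0\quad\text{for all }k\ge2,
\]
solve the weighted estimating equation in $\CC^p$, and average the real parts of the solutions over several draws. Call the result $\tilde\theta$. The same draws give a standard error $\hat\sigma$, and we prove that
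\[
 \frac{\sqrt n\,u^\top(\tilde\theta-\theta^*)}{\hat\sigma}\Rightarrow\mathcal N(0,1)
\]
for $p\le cn/\log n$ if the loss is analytic in a strip, and for $p\le cn$ in the case of least squares. The covariates only need sub-Gaussian marginals. Together with our lower bounds and a consistency theorem, this yields three regimes for a coefficient of a possibly misspecified logistic regression.
\begin{itemize}
 \item If $p\le cn/\log n$, it can be estimated as accurately as in fixed dimension.
 \item If $n/\log n\ll p\le n^{1+o(1)}$, it can be estimated consistently, but at no polynomial rate. The whole proportional regime lies here.
 \item If $p\ge n^{1+a}$ for some $a>0$, it cannot be estimated consistently.
\end{itemize}
We know of no earlier result that identifies the threshold $n/\log n$, or that gives root-$n$ inference for misspecified least squares with an unknown design law when $p\asymp n$.

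The proof rests on the identity $\E[w_iF(w_i)]=F(0)$ for holomorphic $F$. It turns the score of a training point into its leave-one-out score, and this cancels the bias to all orders at once. Complex pseudo-errors were used by Stefanski~\cite{Stefanski} and Stefanski--Cook~\cite{StefanskiCook} to undo Gaussian noise of known variance and to estimate the resulting variance. Our weights are an analogue for sampling noise of unknown law. The fluctuations are handled by leave-one-out expansions, as in \cite{ElKaroui,Louart}, and by Louart's version of the normal approximation of Chatterjee~\cite{Chatterjee}. The lower bounds use a hidden non-Gaussian direction, as in Diakonikolas--Kane--Stewart~\cite{DKS}. The consistency theorem extends to general convex losses the polynomial method of Kong--Valiant~\cite{KongValiant}, who treat least squares and Gaussian logistic models. An impossibility result at $p\ge n^{1+a}$ for signal-to-noise ratios is due to Verzelen--Gassiat~\cite{VG}.

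\tableofcontents

\section{Setting, assumptions, and main results}

\subsection{Notation}

We write $\norm{\cdot}_2$ for the Hermitian norm, $\norm{\cdot}_\infty$ for the maximum norm, $\norm{\cdot}_{\op}$ for the operator norm, and $\Norm{Y}_{L^k}=(\E|Y|^k)^{1/k}$. The symbol $\top$ means transposition \emph{without} conjugation, and $\ii^2=-1$.

The dimension, the law of the data, the loss and the regularizer may all depend on $n$. A number $K\ge1$ is fixed. Constants $C$ may change from line to line and depend only on $K$ and on fixed integers such as the order of a moment. Estimates are stated for $n$ large enough. Since the sequence of laws is arbitrary, all limits are uniform over the laws that satisfy the assumptions.

\subsection{Setting}

Write $z=(x,y)$ and $\psi(y,t)=\partial_tL(y,t)$. Primes on $\psi$ denote derivatives in $t$. Throughout, $L(y,\cdot)$ is convex and
\[
 \rho(\theta)=\tfrac12\theta^\top\Lambda\theta,\qquad 0\preceq\Lambda\preceq KI_p .
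\]

\begin{assumption}[Sub-Gaussian marginals]\label{ass:x}
$\Norm{e^\top x}_{L^k}\le K\sqrt k$ for all unit vectors $e\in\R^p$ and all $k\ge2$.
\end{assumption}

\begin{assumption}[Analytic score]\label{ass:loss}
For every $y$, the function $\psi(y,\cdot)$ extends holomorphically to the strip $\{|\im t|<1/K\}$, and $|\psi'|\le K$ there.
\end{assumption}

\begin{assumption}[Population minimizer]\label{ass:pop}
There is $\theta^*\in\R^p$ such that, with $s:=\psi(y,x^\top\theta^*)$,
\[
 \E[sx]+\Lambda\theta^*=0,\qquad
 H:=\E[\psi'(y,x^\top\theta^*)xx^\top]+\Lambda\succeq K^{-1}I_p,
\]
and $\Norm{s}_{L^k}\le K\sqrt k$ for all $k\ge2$.
\end{assumption}

Assumption~\ref{ass:loss} holds for the logistic, quadratic, log-cosh and pseudo-Huber losses. We do not assume that $\E[s\mid x]=0$, that $x$ is centered, or that its coordinates are independent.

Fix a deterministic unit vector $u=u_n\in\R^p$. The classical influence function and sandwich variance are
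\[
 \varphi_i:=u^\top H^{-1}(s_ix_i+\Lambda\theta^*),\qquad \sigma_*^2:=\E\varphi_1^2,
 \qquad\text{where } s_i:=\psi(y_i,x_i^\top\theta^*).
\]

We now define the estimator. Independently of the data, let $w_1,\dots,w_n$ be independent copies of $2e^{\ii t}$, where $t$ has density $(1+\cos t)/(2\pi)$ on $(-\pi,\pi]$. Then $\E w_i=1$ and $\E w_i^k=0$ for $k\ge2$. Expanding in a power series gives
\begin{equation}\label{eq:key}
 \E[w_iF(w_i)]=F(0)\qquad\text{for every $F$ holomorphic on }\{|\zeta|<3\}.
\end{equation}
Consider the equation
\begin{equation}\label{eq:weighted}
 \sum_{i=1}^nw_i\big(\psi(y_i,x_i^\top\theta)x_i+\Lambda\theta\big)=0,\qquad\theta\in\CC^p .
\end{equation}
Let $\hat\theta(w)$ be its solution in the convex set $\{\theta:\max_i|x_i^\top(\theta-\hat\theta)|\le r/2\}$, where $r=r(K)>0$ is the constant fixed in Section~\ref{sec:trunc}. If $\hat\theta$ or this solution does not exist or is not unique, set $\hat\theta(w)=0$. Take $B$ independent weight vectors $w^1,\dots,w^B$, with $B\to\infty$ arbitrarily slowly and $B\le n$, and put
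\begin{equation}\label{eq:estimator}
 \tilde\theta:=\frac1B\sum_{b=1}^B\re\hat\theta(w^b),
 \qquad
 \hat\sigma^2:=-\frac nB\sum_{b=1}^B\re\Big[\big(u^\top(\hat\theta(w^b)-\tilde\theta)\big)^2\Big].
\end{equation}
The square in $\hat\sigma^2$ is the square of a complex number.

\subsection{Main results}

\begin{theorem}[CLT at the population minimizer]\label{thm:main}
Under Assumptions~\ref{ass:x}--\ref{ass:pop}, there is $c=c(K)>0$ such that, if $p\le cn/\log n$, then
\[
 \sqrt n\,u^\top(\tilde\theta-\theta^*)=-\frac1{\sqrt n}\sum_{i=1}^n\varphi_i+o_{\PP}(1),
 \qquad
 \hat\sigma^2=\sigma_*^2+o_{\PP}(1).
\]
If moreover $\sigma_*^{-1}=O(1)$, then $\sqrt n\,u^\top(\tilde\theta-\theta^*)/\hat\sigma\Rightarrow\mathcal N(0,1)$.
\end{theorem}

For least squares, equation \eqref{eq:weighted} is linear. Its solution need not be localized, and the logarithm disappears.

\begin{theorem}[Least squares in the proportional regime]\label{thm:ols}
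Let $L(y,t)=(y-t)^2/2$ and $\rho=0$, and let Assumptions~\ref{ass:x} and~\ref{ass:pop} hold. In \eqref{eq:estimator}, use
\[
 \hat\theta(w):=\Big(\sum_{i=1}^nw_ix_ix_i^\top\Big)^{-1}\sum_{i=1}^nw_iy_ix_i ,
\]
with the value $0$ if the matrix is singular. There is $c=c(K)>0$ such that, if $p\le cn$ and $\sigma_*^{-1}=O(1)$, then
\[
 \frac{\sqrt n\,u^\top(\tilde\theta-\theta^*)}{\hat\sigma}\Rightarrow\mathcal N(0,1).
\]
Moreover $\hat\sigma^2=\sigma_n^2+o_{\PP}(1)$ for a deterministic sequence with $\sigma_*-o(1)\le\sigma_n\le C$.
\end{theorem}

For the logistic loss, no method can remove the logarithm.

\begin{theorem}[Lower bounds]\label{thm:lower}
Let $y\in\{0,1\}$, $L(y,t)=\log(1+e^t)-yt$ and $\rho=0$. Let $K$ be a large enough absolute constant. Let $\mathcal P$ be the class of laws that satisfy Assumptions~\ref{ass:x}--\ref{ass:pop} and Assumption~\ref{ass:general} below, and under which $x$ has a density in $[1/2,3/2]$ with respect to $\mathcal N(0,I_p)$. Then
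\[
 \liminf_{n\to\infty}\ \inf_T\ \sup_{P\in\mathcal P}\ \PP\big(|T-\theta^*_1|\ge\varepsilon_n\big)\ge\frac12 ,
\]
the infimum being over all estimators, in each of the following cases:
\begin{enumerate}
 \item[(a)] $p\ge n/\log n$ and $\varepsilon_n=\exp\big(-C\sqrt{n\log n/\min(p,n)}\big)$, with $C$ an absolute constant;
 \item[(b)] $p\ge n^{1+a}$ for a fixed $a>0$, and $\varepsilon_n$ is a positive constant depending only on $a$.
\end{enumerate}
\end{theorem}

In case (a), $\varepsilon_n\ge n^{-1/4}$ as soon as $p\ge16C^2n/\log n$, and $\varepsilon_n=n^{-o(1)}$ if $p\log n/n\to\infty$. The designs in $\mathcal P$ are bounded perturbations of a Gaussian law, so they also satisfy a dimension-free Poincar\'e inequality.

The last result shows that case (b) has the right exponent. It needs no smoothness, and replaces Assumptions~\ref{ass:x}--\ref{ass:pop} by the following condition.

\begin{assumption}[General convex losses]\label{ass:general}
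$\Norm{e^\top x}_{L^k}\le Kk$ for all unit vectors $e$ and all $k\ge2$. The loss has a subgradient $\psi$ with $|\psi(y,t)-\psi(y,t')|\le K(1+|t-t'|)$ and $\Norm{\psi(y,0)}_{L^4}\le K$. The risk $R(\theta):=\E[L(y,x^\top\theta)-L(y,0)]+\rho(\theta)$ has a minimizer with $\norm{\theta^*}_2\le K$, and
\[
 R(\theta)-R(\theta^*)\ge K^{-1}\min\big(\norm{\theta-\theta^*}_2^2,1\big),\qquad\theta\in\R^p .
\]
\end{assumption}

This allows the hinge and quantile losses. The moment condition follows from a Poincar\'e inequality and a bounded mean \cite[Appendix~B]{Louart}.

\begin{theorem}[Consistency beyond the proportional regime]\label{thm:consistency}
Under Assumption~\ref{ass:general}, for every $\varepsilon>0$ there are an integer $m=m(K,\varepsilon)$ and an estimator $\check\theta$, constructed from $L,\Lambda,K,\varepsilon$ and the data, such that for all $p$, all $n\ge2m$ and all unit vectors $u$,
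\[
 \E\big(u^\top(\check\theta-\theta^*)\big)^2\le\varepsilon+\frac mn\Big(1+\frac pn\Big)^m .
\]
Letting $\varepsilon\to0$ slowly gives a consistent estimator of $u^\top\theta^*$ whenever $p\le n^{1+o(1)}$.
\end{theorem}

\begin{example}[Why the weights are complex]
Suppose we estimate $\norm{\E x}_2^2$ by $\bar x_w^\top\bar x_w$, where $\bar x_w=n^{-1}\sum_iw_ix_i$ and the weights are iid with mean one. Then
\[
 \E[\bar x_w^\top\bar x_w]=\Big(1-\frac1n\Big)\norm{\E x}_2^2+\E[w_1^2]\,\frac{\E\norm{x}_2^2}{n}.
\]
The last term is the bias of order $p/n$. Real weights have $\E w_1^2\ge1$ and cannot reduce it. Ours remove it.
\end{example}

\begin{remark}[What is not proved]
The constants in Theorems~\ref{thm:main} and~\ref{thm:lower}(a) do not match. Theorem~\ref{thm:ols} requires $p/n$ to be below a small constant, and we do not determine the best one. Its tail assumptions are stronger than the moment assumptions of \cite{CK}. We also do not identify the minimax rate between the two thresholds.
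\end{remark}

The proof of Theorem~\ref{thm:main} has three steps:
\begin{enumerate}
 \item the weighted equation has a solution whose predictions stay in the strip of analyticity (Section~\ref{sec:prelim});
 \item this solution has negligible bias (Section~\ref{sec:bias});
 \item its projections are asymptotically linear (Section~\ref{sec:linear}).
\end{enumerate}
For least squares with $p\asymp n$, the third step is replaced by a normal approximation (Section~\ref{sec:ols}). Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Appendix~\ref{app:consistency} proves Theorem~\ref{thm:consistency}.

\section{Preliminary concentration properties}\label{sec:prelim}

We call the setting of Theorem~\ref{thm:main} the \emph{analytic case}, and that of Theorem~\ref{thm:ols} the \emph{least-squares case}. Put
\[
 \gamma:=\frac pn+n^{-1/4},\qquad t_n:=\lceil n^{2/3}\rceil .
\]
Then $\gamma\log n\le2c$ in the analytic case, and $\gamma\le2c$ in the least-squares case. The small constant $c$ is chosen last, and the constants $C$ do not depend on it. We add one more independent pair $(z_0,w_0)$, so that indices run over $0,\dots,n$.

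\subsection{Basic bounds on the weighted data}

Set $g_i:=s_ix_i+\Lambda\theta^*$ and $H_i:=\psi'(y_i,x_i^\top\theta^*)x_ix_i^\top+\Lambda$. Then $\E g_i=0$ and $\E H_i=H$. The assumptions also give $\norm{\Lambda\theta^*}_2=\norm{\E[sx]}_2\le C$, $\norm{H}_{\op}\le C$ and $\Norm{\norm{x}_2}_{L^k}\le K\sqrt{kp}$.

For $v\in\CC^{n+1}$ with $\norm{v}_\infty\le3$, define
\[
 A_v:=\frac1n\sum_iv_iH_i,\qquad b_v:=\frac1n\sum_iv_ig_i ,
\]
and let $X_v$ be the matrix whose columns are the $x_i$ with $v_i\ne0$. We call $v$ \emph{stable} if
\[
 \norm{A_v-H}_{\op}\le C_1\sqrt\gamma,\qquad\norm{b_v}_2\le C_1\sqrt\gamma,\qquad\norm{X_v}_{\op}\le C_1\sqrt n ,
\]
where $C_1$ is the constant of the next lemma. If $v_i=0$, the stability of $v$ does not depend on $z_i$.

\begin{lemma}[Stability of the weights]\label{lem:stable}
There are $C_1=C_1(K)\ge1$ and an event $\Omega_0$, with $\PP(\Omega_0^c)\le Ce^{-n\gamma}$, on which $\max_i\norm{x_i}_2^2\le C_1n\gamma$ and every $v$ with $\norm{v}_\infty\le3$ that differs from $w$ in at most $2t_n$ coordinates is stable.
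\end{lemma}

\begin{proof}
Let $X=(x_0,\dots,x_n)$ and condition on $w$. For a real unit vector $e$, the variables $e^\top(H_i-H)e$, $e^\top g_i$ and $(e^\top x_i)^2-\E(e^\top x)^2$ are centered, with sub-exponential norm at most $C$. Apply Bernstein's inequality, separately for the real and imaginary parts of the weights, and take a union bound over a $1/4$-net of at most $9^p$ unit vectors \cite[Chapters~2 and~4]{Vershynin}. Outside probability $Ce^{-n\gamma}$, this gives
\[
 \Big|\frac1n\sum_iw_i(H_i-H)\Big|_{\op}+\norm{b_w}_2\le C\sqrt\gamma,\qquad\norm{X}_{\op}^2\le Cn .
\]
Hoeffding's inequality gives $|n^{-1}\sum_iw_i-1|\le C\sqrt\gamma$ with the same probability. Hence $\norm{A_w-H}_{\op}\le C\sqrt\gamma$.

There are at most $(n+2)^{2t_n}\le e^{n\gamma}$ sets $J$ with $|J|\le2t_n$. The same inequality and net, with a further union bound over $J$, give
\[
 \Big|\sum_{j\in J}x_jx_j^\top\Big|_{\op}+\sum_{j\in J}s_j^2\le Cn\gamma\qquad\text{for all such }J,
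\]
outside probability $Ce^{-n\gamma}$. Singletons give the bound on $\norm{x_i}_2$. If $v=w$ outside $J$, then $\norm{A_v-A_w}_{\op}+\norm{b_v-b_w}_2\le C\gamma$, which proves the lemma.
\end{proof}

\subsection{A truncated estimating equation}\label{sec:trunc}

Let $\psi_d(z)$ be the $d$th Taylor coefficient of $\psi(y,\cdot)$ at $x^\top\theta^*$. Cauchy's estimate for $\psi'$ gives $d|\psi_d|\le K^d$ for $d\ge1$. Define
\[
 h_i(t):=\sum_{d\ge2}\psi_d(z_i)t^d,\qquad r:=\frac1{24K^3C_1^2}.
\]
For $|t|\le r$ we have $|h_i'(t)|\le2K^2|t|$ and $|h_i''(t)|\le C$. Let $\Pi$ be the projection of $\CC$ onto the disc $\{|t|\le r\}$. The function $\tilde h_i:=h_i\circ\Pi$ is $2K^2r$-Lipschitz on $\CC$. For $\delta\in\CC^p$, put
\[
 \tilde g_i(\delta):=g_i+H_i\delta+\tilde h_i(x_i^\top\delta)x_i,\qquad F_v(\delta):=\frac1n\sum_iv_i\tilde g_i(\delta).
\]
If $|x_i^\top\delta|\le r$, then $\tilde g_i(\delta)$ is the $i$th score in \eqref{eq:weighted} at $\theta=\theta^*+\delta$. In the least-squares case $h_i=0$, and this holds for every $\delta$.

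\begin{lemma}[Solution of the truncated equation]\label{lem:root}
If $v$ is stable, then $F_v$ has a unique zero $\delta_v$, with $\norm{\delta_v}_2\le2KC_1\sqrt\gamma$, and
\begin{equation}\label{eq:inverse}
 \norm{\delta-\delta'}_2\le2K\norm{F_v(\delta)-F_v(\delta')}_2,\qquad\delta,\delta'\in\CC^p .
\end{equation}
Moreover, for every $\delta$, the symmetric matrix
\[
 \mathcal J_v(\delta):=A_v+\frac1n\sum_iv_ih_i'\big(\Pi(x_i^\top\delta)\big)x_ix_i^\top
\]
is invertible, and $\norm{\mathcal J_v(\delta)^{-1}}_{\op}\le2K$.
\end{lemma}

\begin{proof}
Both the Lipschitz constant of $\delta\mapsto F_v(\delta)-H\delta$ and the norm $\norm{\mathcal J_v(\delta)-H}_{\op}$ are at most
\[
 C_1\sqrt\gamma+3\cdot2K^2r\,\frac{\norm{X_v}_{\op}^2}{n}\le C_1\sqrt\gamma+\frac1{4K}\le\frac1{2K}.
\]
Since $\norm{H^{-1}}_{\op}\le K$, the map $\delta\mapsto\delta-H^{-1}F_v(\delta)$ is a $1/2$-contraction. All the claims follow, using $F_v(0)=b_v$.
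\end{proof}

Set $\delta_v:=0$ when $v$ is not stable. Then $\norm{\delta_v}_2\le2KC_1\sqrt\gamma$ always. The vector $\delta_v$ does not depend on $z_i$ when $v_i=0$, and $\delta_{\bar v}=\overline{\delta_v}$.

\subsection{Localization of the predictions}

\begin{lemma}[Uniform prediction bound]\label{lem:local}
In the analytic case there is an event $\Omega\subset\Omega_0$, with $\PP(\Omega^c)\le n^{-20}$, on which
\[
 \max_{0\le j\le n}|x_j^\top\delta_v|\le r/4
\]
for every $v$ with $\norm{v}_\infty\le3$ that differs from $w$ in at most two coordinates.
\end{lemma}

\begin{proof}
For a set $S$ of at most three indices, let $\delta^S$ be the vector $\delta_v$ obtained by setting the coordinates of $w$ in $S$ to zero. It is independent of $(z_l)_{l\in S}$ and has norm at most $C\sqrt\gamma$. For $l\in S$, Assumption~\ref{ass:x} therefore gives
\[
 \PP\big(|x_l^\top\delta^S|>r/8\big)\le C\exp\big(-r^2/(C\gamma)\big)\le n^{-30},
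\]
because $\gamma\log n\le2c$. Let $\Omega$ be the part of $\Omega_0$ on which $|x_l^\top\delta^S|\le r/8$ for all such $S$ and $l$, and $\max_l|s_l|\le C\sqrt{\log n}$. A union bound gives $\PP(\Omega^c)\le n^{-20}$.

Given $v$ and $j$, let $S$ consist of $j$ and the coordinates where $v\ne w$. On $\Omega$,
\[
 \norm{F_v(\delta^S)}_2=\Big|\frac1n\sum_{l\in S}v_l\tilde g_l(\delta^S)\Big|_2\le\frac Cn\sum_{l\in S}(1+\norm{x_l}_2)(1+|s_l|).
\]
By \eqref{eq:inverse} and $\norm{x_l}_2^2\le C_1n\gamma$, we get $|x_j^\top(\delta_v-\delta^S)|\le C\gamma\sqrt{\log n}$. This is at most $r/8$ for large $n$.
\end{proof}

In the least-squares case, set $\Omega:=\Omega_0$. In both cases, write
\[
 \hat\delta:=\delta_{(0,w_1,\dots,w_n)},
\]
and for $i\ge1$ let $\hat\delta_{-i}$ be the same vector with $w_i$ also replaced by zero.

\begin{corollary}[Identification of the solution]\label{cor:ident}
In both cases, $\hat\theta(w)=\theta^*+\hat\delta$ with probability at least $1-2n^{-20}$.
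\end{corollary}

\begin{proof}
The least-squares case follows from Lemmas~\ref{lem:stable} and~\ref{lem:root}.

In the analytic case, the preceding proofs use only that the weights are independent, bounded by $2$ and of mean one. They therefore apply also to the weights $w_i\equiv1$. Work on the intersection of the two events $\Omega$, and let $\delta^{\circ}:=\delta_{(0,1,\dots,1)}$. This vector is real, and $\theta^*+\delta^{\circ}$ is a critical point of the convex empirical risk with invertible Hessian. Hence $\hat\theta=\theta^*+\delta^{\circ}$ is the unique minimizer.

The point $\theta^*+\hat\delta$ solves \eqref{eq:weighted}, and $\max_i|x_i^\top(\hat\delta-\delta^\circ)|\le r/2$. Any solution $\theta$ in the set defining $\hat\theta(w)$ has $\max_i|x_i^\top(\theta-\theta^*)|\le3r/4$. Then $\theta-\theta^*$ solves the truncated equation, so it equals $\hat\delta$.
\end{proof}

\section{Leave-one-out expansion}

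\subsection{Cancellation of the bias}\label{sec:bias}

The results of this subsection hold in both cases. Let $\mathcal B$ be the open ball of radius $3KC_1\sqrt\gamma\le1$ in $\CC^p$.

\begin{lemma}[The estimating equation at a fresh point]\label{lem:identity}
Let $q:\mathcal B\to\CC^p$ be deterministic and holomorphic, with $\norm{q}_2\le C$. Let $Y$ be a symmetric function of $z_0,\dots,z_n$. Then
\[
 \big|\E\big[Y\,q(\hat\delta)^\top\tilde g_0(\hat\delta)\big]\big|\le Cn^{-9}\Norm{Y}_{L^4}.
\]
\end{lemma}

\begin{proof}
Fix $i\in\{0,\dots,n\}$. Let $v(\zeta)$ be the vector $w$ with $w_i$ replaced by $\zeta$, and put
\[
 Q_i(\zeta):=q(\delta_{v(\zeta)})^\top\tilde g_i(\delta_{v(\zeta)}).
\]
Let $E_i$ be the event that, for all $|\zeta|<3$, the vector $v(\zeta)$ is stable and, in the analytic case, $\max_j|x_j^\top\delta_{v(\zeta)}|\le r/4$. This event contains $\Omega$ and does not depend on $w_i$.

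On $E_i$, the map $(\zeta,\delta)\mapsto F_{v(\zeta)}(\delta)$ is holomorphic near each point $(\zeta,\delta_{v(\zeta)})$, with invertible Jacobian $\mathcal J_{v(\zeta)}(\delta_{v(\zeta)})$ in $\delta$. By the implicit function theorem and the uniqueness in Lemma~\ref{lem:root}, the function $\zeta\mapsto\delta_{v(\zeta)}$ is holomorphic on $\{|\zeta|<3\}$. So is $Q_i$. Integrating over $w_i$ with \eqref{eq:key} gives
\begin{equation}\label{eq:swap}
 \E[Y\one_{E_i}w_iQ_i(w_i)]=\E[Y\one_{E_i}Q_i(0)].
\end{equation}

We always have $|Q_i|\le C(1+s_i^2+\norm{x_i}_2^2)$, and this bound has $L^4$ norm at most $Cn$. By H\"older's inequality, we may replace $\one_{E_i}$ by $\one_\Omega$ on the left of \eqref{eq:swap}, and by $1$ on the right, at a cost of $Cn\,\PP(\Omega^c)^{1/2}\Norm{Y}_{L^4}\le Cn^{-9}\Norm{Y}_{L^4}$.

Now average over $i$. On $\Omega$, we have $\sum_iw_iQ_i(w_i)=n\,q(\delta_w)^\top F_w(\delta_w)=0$. By symmetry, all the terms $\E[YQ_i(0)]$ equal $\E[Yq(\hat\delta)^\top\tilde g_0(\hat\delta)]$.
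\end{proof}

\begin{proposition}[Vanishing holomorphic moments]\label{prop:bias}
For every real unit vector $e$ and for $k=1,2$,
\[
 \big|\E(e^\top\hat\delta)^k\big|\le Cn^{-9}.
\]
\end{proposition}

\begin{proof}
For deterministic $\delta$, let $\bar g(\delta):=\E\tilde g_0(\delta)=H\delta+\E[\tilde h_0(x_0^\top\delta)x_0]$. We first construct a symmetric matrix polynomial $M$ such that, on $\mathcal B$,
\begin{equation}\label{eq:M}
 \norm{M(\delta)^{-1}}_{\op}\le2K,\qquad\norm{\bar g(\delta)-M(\delta)\delta}_2\le Cn^{-10}.
\end{equation}
In the least-squares case, take $M=H$. In the analytic case, let $D:=\lceil10\log n\rceil$ and
\[
 M(\delta):=H+\sum_{d=2}^D\E\big[\psi_d(z)(x^\top\delta)^{d-1}xx^\top\big].
\]
By H\"older's inequality and Assumption~\ref{ass:x}, the $d$th term has operator norm at most $C(C\sqrt{D\gamma})^{d-1}$ on $\mathcal B$. Since $D\gamma\le22c$, the sum has norm at most $1/(2K)$. This proves the first bound in \eqref{eq:M}.

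Next, $Kr\le1/2$ implies
\[
 \Big|\tilde h_0(t)-\sum_{d=2}^D\psi_d(z_0)t^d\Big|\le2(|t|/r)^{D+1},\qquad t\in\CC .
\]
For $|t|\le r$, this is a bound on the tail of the series. For $|t|>r$, each of the two terms on the left is at most $(|t|/r)^{D+1}$. Therefore
\[
 \norm{\bar g(\delta)-M(\delta)\delta}_2\le C\big(C\sqrt{D\gamma}/r\big)^{D+1}\le Ce^{-D},
\]
which is the second bound in \eqref{eq:M}.

Apply Lemma~\ref{lem:identity} with $Y=1$ and $q(\delta)=(e^\top\delta)^{k-1}M(\delta)^{-1}e$. As $z_0$ is independent of $\hat\delta$, we obtain $|\E[q(\hat\delta)^\top\bar g(\hat\delta)]|\le Cn^{-9}$. By \eqref{eq:M}, $q(\delta)^\top\bar g(\delta)=(e^\top\delta)^k+O(n^{-10})$ on $\mathcal B$.
\end{proof}

\subsection{First-order expansion}\label{sec:linear}

\begin{proposition}[Asymptotic linearity of one draw]\label{prop:linear}
In the analytic case,
\[
 \Big\|\sqrt n\,u^\top\hat\delta+\frac1{\sqrt n}\sum_{i=1}^nw_i\varphi_i\Big\|_{L^2}\le C\gamma^{1/4}.
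\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bias}, the mean of this variable is $O(n^{-8})$. By the Efron--Stein inequality for the independent pairs $(z_i,w_i)$, it suffices to show that
\begin{equation}\label{eq:increment}
 \Norm{n\,u^\top(\hat\delta-\hat\delta_{-i})+w_i\varphi_i}_{L^2}\le C\gamma^{1/4},\qquad1\le i\le n .
\end{equation}
The event $\Omega^c$ contributes $O(n^{-5})$ to this norm.

Let $v$ be the weight vector defining $\hat\delta_{-i}$. Set $G:=\mathcal J_v(\hat\delta_{-i})^{-1}$ if $v$ is stable, and $G:=H^{-1}$ otherwise. This symmetric matrix is independent of $(z_i,w_i)$, and $\norm{G}_{\op}\le2K$. Put
\[
 \Delta:=-\frac{w_i}{n}G\tilde g_i(\hat\delta),\qquad \ell_j:=x_j^\top\hat\delta_{-i}.
\]
Sums over $j$ below exclude $0$ and $i$.

\emph{Step 1: $\Delta$ approximates the displacement.}
On $\Omega$, we have $F_v(\hat\delta)=-w_i\tilde g_i(\hat\delta)/n=G^{-1}\Delta$ and
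\[
 F_v(\hat\delta_{-i}+\Delta)=G^{-1}\Delta+\frac1n\sum_jw_j\epsilon_jx_j,
 \qquad
 \epsilon_j:=\tilde h_j(\ell_j+x_j^\top\Delta)-\tilde h_j(\ell_j)-h_j'(\ell_j)x_j^\top\Delta .
\]
Since $|\ell_j|\le r/4$, we have $|\epsilon_j|\le C|x_j^\top\Delta|^2$. This follows from Taylor's formula if $|x_j^\top\Delta|\le r/2$, and from the Lipschitz bound otherwise. Thus \eqref{eq:inverse} gives
\[
 \norm{\hat\delta-\hat\delta_{-i}-\Delta}_2^2\le\frac Cn\sum_j|x_j^\top\Delta|^4 .
\]
On $\Omega$ we also have
\[
 n|x_j^\top\Delta|\le C(1+|s_i|)\,|x_j^\top Gx_i|+C\norm{x_j}_2 .
\]
The right side has $L^4$ norm at most $C\sqrt p$, because $Gx_j$ is independent of $x_i$. Hence
\begin{equation}\label{eq:step1}
 \big\|\one_\Omega\,n\norm{\hat\delta-\hat\delta_{-i}-\Delta}_2\big\|_{L^2}\le Cp/n\le C\gamma .
\end{equation}

\emph{Step 2: the projection of $\Delta$.}
We write
\begin{equation}\label{eq:step2}
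 n\,u^\top\Delta+w_i\varphi_i=-w_i(Gu)^\top\big(\tilde g_i(\hat\delta)-g_i\big)-w_i\big((G-H^{-1})u\big)^\top g_i .
\end{equation}
The first term has modulus at most $C|x_i^\top Gu|\,|x_i^\top\hat\delta|+C\sqrt\gamma$. On $\Omega$, \eqref{eq:inverse} gives $\norm{\hat\delta-\hat\delta_{-i}}_2\le C(1+\norm{x_i}_2)(1+|s_i|)/n$, and so
\[
 |x_i^\top\hat\delta|\le|x_i^\top\hat\delta_{-i}|+C\gamma(1+|s_i|).
\]
The right side has $L^4$ norm at most $C\sqrt\gamma$. The first term of \eqref{eq:step2}, restricted to $\Omega$, therefore has $L^2$ norm at most $C\sqrt\gamma$.

By independence, the second term has $L^2$ norm at most $C\Norm{\norm{(G-H^{-1})u}_2}_{L^2}$. Let $u_0:=H^{-1}u$, so that $(G-H^{-1})u=G(H-G^{-1})u_0$. This vector vanishes unless $v$ is stable. If $v$ is stable, then
\[
 \norm{(G^{-1}-H)u_0}_2\le C\sqrt\gamma+C\Big(\frac1n\sum_j|\Pi \ell_j|^2(x_j^\top u_0)^2\Big)^{1/2},
 \qquad
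 \frac1n\sum_j|\Pi \ell_j|^4\le\frac{r^2}n\sum_j|\ell_j|^2\le C\gamma .
\]
Cauchy--Schwarz and $\E(x^\top u_0)^4\le C$ now bound the second term of \eqref{eq:step2} by $C\gamma^{1/4}$ in $L^2$. Together with \eqref{eq:step1}, this proves \eqref{eq:increment}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $a_b$ be the value of $\sqrt n\,u^\top\hat\delta$ for the weights $w^b$. Given the data $Z=(z_1,\dots,z_n)$, the $a_b$ are iid. Since $B\le n$, Corollary~\ref{cor:ident} shows that, in both cases and with probability tending to one,
\begin{equation}\label{eq:reduction}
 \sqrt n\,u^\top(\tilde\theta-\theta^*)=\frac1B\sum_{b}\re a_b,
 \qquad
 \hat\sigma^2=\Big(\frac1B\sum_b\re a_b\Big)^2-\frac1B\sum_b\re(a_b^2).
\end{equation}

In the analytic case, put $a_b^0:=-n^{-1/2}\sum_iw_i^b\varphi_i$ and $T^0:=-n^{-1/2}\sum_i\varphi_i$. The variables $a_b^0$ are bounded in $L^4$. Since $\E w_i=1$ and $\E w_i^2=0$,
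\[
 \E[a_b^0\mid Z]=T^0,\qquad\E[(a_b^0)^2\mid Z]=(T^0)^2-\frac1n\sum_i\varphi_i^2 .
\]
Proposition~\ref{prop:linear} gives $\Norm{a_b-a_b^0}_{L^2}\to0$, and hence $\Norm{a_b^2-(a_b^0)^2}_{L^1}\to0$. As $B\to\infty$, Chebyshev's inequality yields
\[
 \frac1B\sum_ba_b=T^0+o_{\PP}(1),\qquad\frac1B\sum_ba_b^2=(T^0)^2-\sigma_*^2+o_{\PP}(1).
\]
The two expansions in the theorem follow from \eqref{eq:reduction}. The normal limit follows from Lyapunov's theorem, since $\E|\varphi_1|^3\le C$. \qed

\section{Normal approximation in the proportional regime}\label{sec:ols}

This section concerns the least-squares case. Here $\PP(\Omega^c)$ decays faster than any power of $n$.

\subsection{Two general inequalities}

We use the following bound from \cite[Theorem~2.2 and Remark~2.3]{Louart}, which builds on \cite{Chatterjee}. Let $\xi=(\xi_1,\dots,\xi_n)$ have independent entries, and let $\xi^{[i-1]}$ be obtained by resampling the first $i-1$ entries. Let $\E_i$ and $\Cov_i$ refer to integration over $\xi_i$ alone. If $S=S(\xi)$ is real with variance $\sigma^2>0$, and $c_i:=\Cov_i(S(\xi),S(\xi^{[i-1]}))$, then the Wasserstein distance satisfies
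\begin{equation}\label{eq:stein}
 d_W\Big(\frac{S-\E S}{\sigma},\mathcal N(0,1)\Big)\le\frac1{\sigma^2}\sum_{i=1}^n\sqrt{\Var(c_i)}+\frac4{\sigma^3}\sum_{i=1}^n\E|S-\E_iS|^3 .
\end{equation}

We also use concentration for the Hamming distance $d_H$ \cite[Proposition~2.1.1]{Talagrand}. For a measurable set $\mathcal A$ in a product of $N$ probability spaces,
\begin{equation}\label{eq:hamming}
 \PP\big(d_H(\cdot,\mathcal A)\ge t\big)\le\PP(\mathcal A)^{-1}e^{-t^2/N}.
\end{equation}

\subsection{Sensitivity of the increments}

Fix $i\ge1$, and call $\eta=(z_j,w_j)_{j\ne0,i}$ the \emph{environment}. Let $v$ be the weight vector defining $\hat\delta_{-i}$, and write $\delta=\hat\delta_{-i}$. Set $G:=A_v^{-1}$ if $v$ is stable, and $G:=H^{-1}$ otherwise. For a new observation $z$ with weight $\zeta$ of modulus $2$, define
\[
 f_\eta(z,\zeta):=-\frac{\zeta\,(x^\top Gu)(s+x^\top\delta)}{1+\zeta\,x^\top Gx/n}\,\one\{\norm{x}_2^2\le n/(8K)\}.
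\]
Where the indicator is nonzero, the denominator has modulus at least $1/2$. So each moment of $f_\eta$ under the law of $(z_i,w_i)$ is bounded uniformly in $\eta$. On $\Omega$, the Sherman--Morrison formula gives
\begin{equation}\label{eq:SM}
 n\,u^\top(\hat\delta-\hat\delta_{-i})=f_\eta(z_i,w_i).
\end{equation}

\begin{lemma}[Continuity in the environment]\label{lem:env}
There is a set of \emph{regular} environments, of probability $1-o(1)$, such that
\[
 \Norm{f_\eta-f_{\eta'}}_{L^2}\le Cn^{-1/15}
\]
whenever $\eta$ and $\eta'$ are regular and differ in at most $t_n$ entries. The norm is taken over $(z_i,w_i)$.
\end{lemma}

\begin{proof}
Call $\eta$ regular if $v$ is stable, remains stable when any $t_n$ or fewer weights are set to zero, and
\[
 \max_{j\ne0,i}\big(|x_j^\top Gu|+|s_j+x_j^\top\delta|\big)\le n^{1/10}.
\]
Let $G_J$ and $\delta_J$ be the analogues of $G$ and $\delta$ after deleting the entries in $J$. The stability conditions hold on $\Omega$. On this event, we also have
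\[
 x_j^\top Gu=\frac{x_j^\top G_{\{j\}}u}{1+w_jx_j^\top G_{\{j\}}x_j/n},
 \qquad
 s_j+x_j^\top\delta=\frac{s_j+x_j^\top\delta_{\{j\}}}{1+w_jx_j^\top G_{\{j\}}x_j/n}.
\]
The numerators are sub-Gaussian, and the denominators have modulus at least $1/2$. So $\eta$ is regular with probability $1-o(1)$.

Let $\eta$ be regular and $|J|\le t_n$. The identities
\[
 G_Ju-Gu=\frac1nG_J\sum_{j\in J}w_j(x_j^\top Gu)x_j,
 \qquad
 \delta_J-\delta=\frac1nG_J\sum_{j\in J}w_j(s_j+x_j^\top\delta)x_j
\]
show that both vectors have norm at most $Cn^{-1/2}t_n^{1/2}n^{1/10}\le Cn^{-1/15}$. The matrix $G_J-G$ has rank at most $t_n$ and norm at most $4K$. Its singular value decomposition gives, for a fresh $x$,
\[
 \Norm{x^\top(G_J-G)x/n}_{L^4}\le Ct_n/n\le Cn^{-1/3}.
\]
By H\"older's inequality, deleting $J$ changes $f_\eta$ by at most $Cn^{-1/15}$ in $L^2$. Two environments that agree outside $J$ coincide after this deletion, and the lemma follows.
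\end{proof}

\begin{proposition}[Joint normality of the draws]\label{prop:joint}
We have $\Norm{a_1}_{L^6}\le C$. For each fixed $k$, every subsequential limit in law of $(a_1,\dots,a_k)$ is a centered Gaussian vector of $\CC^k=\R^{2k}$.
\end{proposition}

\begin{proof}
By \eqref{eq:SM}, $\Norm{\sqrt n\,u^\top(\hat\delta-\hat\delta_{-i})}_{L^6}\le Cn^{-1/2}$. The martingale differences of $a_1$ along the pairs $(z_i,w_i)$ satisfy the same bound. Burkholder's inequality and Proposition~\ref{prop:bias} give $\Norm{a_1}_{L^6}\le C$ and $\E a_1\to0$.

Fix $\alpha_1,\dots,\alpha_k\in\CC$ of modulus at most one. Regard $S:=\re\sum_b\alpha_ba_b$ as a function of the independent variables $\xi_j=(z_j,w_j^1,\dots,w_j^k)$. The increment bound gives
\[
 \sum_i\E|S-\E_iS|^3\le Cn^{-1/2}.
\]
Let $\eta_1,\dots,\eta_k$ be the environments of the index $i$ in $\xi$, and $\eta_1',\dots,\eta_k'$ those in $\xi^{[i-1]}$. By \eqref{eq:SM}, $\Norm{nc_i-\Gamma_i}_{L^2}\to0$ uniformly in $i$, where
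\[
 \Gamma_i:=\Cov_i\Big(\re\sum_b\alpha_bf_{\eta_b}(z_i,w_i^b),\ \re\sum_b\alpha_bf_{\eta'_b}(z_i,w_i^b)\Big).
\]

The variable $\Gamma_i$ is bounded by $C$, and is a function of at most $2n$ independent variables. Let $\mathcal G$ be the set where all $2k$ environments are regular, and let $\mu$ be a median of $\Gamma_i$. Both $\mathcal G\cap\{\Gamma_i\le\mu\}$ and $\mathcal G\cap\{\Gamma_i\ge\mu\}$ have probability at least $1/4$. By \eqref{eq:hamming}, with probability $1-o(1)$ a point lies in $\mathcal G$ and within distance $t_n$ of each of these sets. At such a point, Lemma~\ref{lem:env} gives $|\Gamma_i-\mu|\le Cn^{-1/15}$. Hence $\max_i\Var(\Gamma_i)\to0$, and so $\sum_i\sqrt{\Var(c_i)}\to0$.

Consider a subsequence along which $\Var(S)$ converges. If the limit is positive, \eqref{eq:stein} shows that $S$ has a centered normal limit. If it is zero, then $S\to0$ in $L^2$. The Cram\'er--Wold theorem completes the proof.
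\end{proof}

\subsection{Proof of Theorem~\ref{thm:ols}}

Define
\[
 T:=\E[a_1\mid Z],\qquad V:=T^2-\E[a_1^2\mid Z]=-\tfrac12\E[(a_1-a_2)^2\mid Z],\qquad\sigma_n^2:=\E T^2\le C .
\]
The variables $T$ and $V$ are real, because $w$ and $\bar w$ have the same law. By \eqref{eq:reduction} and conditional Chebyshev,
\[
 \sqrt n\,u^\top(\tilde\theta-\theta^*)=T+o_{\PP}(1),\qquad\hat\sigma^2=V+o_{\PP}(1).
\]

\emph{Normality.} For every $k$, we have $\Norm{T-k^{-1}\sum_{b\le k}\re a_b}_{L^2}\le C/\sqrt k$. Apply Proposition~\ref{prop:joint}, and then let $k\to\infty$. This shows that $T\Rightarrow\mathcal N(0,\sigma^2)$ along every subsequence with $\sigma_n\to\sigma$.

\emph{The variance estimate.} Proposition~\ref{prop:bias} gives $\E a_1^2\to0$, so $\E V=\sigma_n^2+o(1)$. Moreover,
\[
 4\Var(V)=\E\big[(a_1-a_2)^2(a_3-a_4)^2\big]-\E(a_1-a_2)^2\,\E(a_3-a_4)^2 .
\]
Given $Z$, the variables $a_1-a_2$ and $a_3-a_4$ are independent and centered. They are therefore uncorrelated as vectors of $\R^2$, and by Proposition~\ref{prop:joint} they are independent in every subsequential limit. The $L^6$ bound lets us pass to the limit in fourth moments. Thus $\Var(V)\to0$.

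\emph{Nondegeneracy.} Apply Lemma~\ref{lem:identity} with $Y=\sum_{j=0}^n\varphi_j$ and $q=H^{-1}u$. Since $\tilde g_0(\hat\delta)=g_0+H_0\hat\delta$, integrating over $z_0$ gives
\[
 \E\Big[u^\top\hat\delta\sum_{j=1}^n\varphi_j\Big]+\sigma_*^2+u^\top H^{-1}\E[\varphi_0H_0]\,\E\hat\delta=o(1).
\]
The third term is $o(1)$, by Proposition~\ref{prop:bias} and $\norm{\E[\varphi_0H_0]}_{\op}\le C$. The first term equals $\E[Tn^{-1/2}\sum_{j\ge1}\varphi_j]$, whose modulus is at most $\sigma_n\sigma_*$. Hence $\sigma_n\ge\sigma_*-o(1)$. Slutsky's lemma completes the proof. \qed

\section{Lower bounds for logistic regression}\label{sec:lower}

We hide a direction in the data. On one half of the sample space, the labels reveal it only weakly. On the other half, the law of the covariates is perturbed along it. The perturbation cannot be detected, but it moves $\theta^*_1$.

\subsection{Two families of laws}

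The logistic score is $\psi(y,t)=\tau(t)-\bar y/2$, where $\tau(t):=\frac12\tanh(t/2)$ and $\bar y:=2y-1$. Write $x=(\xi,x')\in\R\times\R^{p-1}$. Let $Q$ be the law under which $x\sim\mathcal N(0,I_p)$ and $\bar y$ is an independent uniform sign. Let $N$ denote a standard normal variable.

Fix $0<\alpha\le\alpha_0$, where $\alpha_0\le1/10$ is a small absolute constant, and an odd measurable function $f:\R\to[-1,1]$. Put
\[
 \beta:=\frac{4\,\E[N\tau(\alpha N)]}{\E|N|}\le2\alpha,\qquad I:=\E[\tau(\alpha N)f(N)].
\]
For $\nu\in\{\pm(p-1)^{-1/2}\}^{p-1}$ and $j\in\{0,1\}$, define the probability measure $P_{\nu,j}$ by
\[
 \frac{dP_{\nu,j}}{dQ}=1+\beta\,\one\{\xi<0\}\,\bar y\sgn(\nu^\top x')+j\alpha\,\one\{\xi>0\}\,f(\nu^\top x').
\]

\begin{lemma}[Separation]\label{lem:separation}
All the laws $P_{\nu,j}$ belong to $\mathcal P$. Under $P_{\nu,0}$ we have $\theta_1^*=0$, and under $P_{\nu,1}$ we have $|\theta^*_1|\ge\alpha|I|/\sqrt{2\pi}$.
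\end{lemma}

\begin{proof}
Let $\theta_\nu:=(0,\alpha\nu)$ and $t:=\nu^\top x'$. The gradient of the risk at $\theta_\nu$ is $\E[(\tau(\alpha t)-\bar y/2)x]$. Its components orthogonal to $e_1$ and $(0,\nu)$ vanish by independence. Its component along $(0,\nu)$ is
\[
 \E[N\tau(\alpha N)]-\frac\beta4\E|N|+\frac{j\alpha}2\E[N\tau(\alpha N)f(N)]=0,
\]
by the choice of $\beta$ and because the last integrand is odd. Its component along $e_1$ is $j\alpha\E[N\one\{N>0\}]I$. Thus
\[
 \nabla R(\theta_\nu)=jg\,e_1,\qquad g:=\alpha I/\sqrt{2\pi}.
\]

The density of $x$ with respect to $\mathcal N(0,I_p)$ lies in $[1/2,3/2]$. Hence $\nabla^2R\preceq I_p$ everywhere, and $\nabla^2R\succeq c_0I_p$ on $\{\norm{\theta}_2\le3\}$ for an absolute constant $c_0>0$. Since $|g|\le\alpha_0$, for small $\alpha_0$ the risk has a unique minimizer, within distance $1/2$ of $\theta_\nu$. Assumptions~\ref{ass:x}--\ref{ass:general} follow, with an absolute $K$.

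If $j=0$, then $\theta^*=\theta_\nu$. If $j=1$, co-coercivity of the $1$-Lipschitz gradient gives
\[
 -g\,\theta_1^*=\nabla R(\theta_\nu)^\top(\theta_\nu-\theta^*)\ge\norm{\nabla R(\theta_\nu)}_2^2=g^2 . \qedhere
\]
\end{proof}

Let $\mathbf P_j$ be the average of $P_{\nu,j}^{\otimes n}$ over a uniform $\nu$. Set $\kappa(\lambda):=\E[f(N)f(N')]$, where $(N,N')$ is a standard Gaussian pair with correlation $\lambda$.

\begin{lemma}[Indistinguishability]\label{lem:tv}
For every $\lambda_0\in(0,1)$,
\[
 4\,d_{\mathrm{TV}}(\mathbf P_0,\mathbf P_1)^2\le\exp\Big(n\sup_{|\lambda|\le\lambda_0}|\kappa(\lambda)|\Big)-1+2\exp\Big(2n\alpha^2-\frac{(p-1)\lambda_0^2}4\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal D$ consist of the signs of all the $\xi_i$, together with the observations for which $\xi_i<0$. The law of $(\nu,\mathcal D)$ does not depend on $j$. Given $(\nu,\mathcal D)$, the remaining $n_+\le n$ observations are iid, with density $1+j\alpha f(\nu^\top x')$ with respect to $Q(\cdot\mid\xi>0)$.

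Let $\nu'$ be a conditionally independent copy of $\nu$ given $\mathcal D$. The $\chi^2$ divergence of $\mathbf P_1(\cdot\mid\mathcal D)$ from $\mathbf P_0(\cdot\mid\mathcal D)$ equals
\[
 \E\big[(1+\alpha^2\kappa(\nu^\top\nu'))^{n_+}\mid\mathcal D\big]-1 .
\]
Using $4d_{\mathrm{TV}}^2\le\chi^2$, Jensen's inequality and $|\kappa|\le1$, we get
\[
 4\,d_{\mathrm{TV}}(\mathbf P_0,\mathbf P_1)^2\le\exp\Big(n\sup_{|\lambda|\le\lambda_0}|\kappa(\lambda)|\Big)-1+e^{n\alpha^2}\,\PP(|\nu^\top\nu'|>\lambda_0).
\]

To bound the last probability, cons ider a reference law under which $\mathcal D$ is generated from $Q^{\otimes n}$, independently of $\nu$, while $\nu'$ is drawn from $\mathcal D$ by the same Markov kernel as before. Under this law $\nu$ and $\nu'$ are independent, so Hoeffding's inequality bounds the probability by $2e^{-(p-1)\lambda_0^2/2}$. The true law has density
\[
 \prod_{i:\,\xi_i<0}\big(1+\beta\bar y_i\sgn(\nu^\top x_i')\big)
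\]
with respect to the reference law. The second moment of this density is $(1+\beta^2/2)^n\le e^{2n\alpha^2}$. Cauchy--Schwarz gives
\[
 \PP(|\nu^\top\nu'|>\lambda_0)\le2\exp\big(n\alpha^2-(p-1)\lambda_0^2/4\big). \qedhere
\]
\end{proof}

The next lemma is the only place where the poles of the logistic function enter.

\begin{lemma}[Contribution of the first pole]\label{lem:pole}
If $0<\alpha\le1$ and $\omega\ge2\pi/\alpha$, then $\E[\tau(\alpha N)\sin(\omega N)]\ge e^{-\pi\omega/\alpha}$.
\end{lemma}

\begin{proof}
The expectation is the imaginary part of
\[
 \frac1{\sqrt{2\pi}}\int_\R\tau(\alpha t)\,e^{\ii\omega t-t^2/2}\,dt .
\]
Move the contour to the line $\im t=2\pi/\alpha$. We cross one pole, at $t=\ii\pi/\alpha$, where $\tau(\alpha t)$ has residue $1/\alpha$. It contributes
\[
 \ii\,\frac{\sqrt{2\pi}}\alpha\exp\Big(\frac{\pi^2}{2\alpha^2}-\frac{\pi\omega}\alpha\Big),
\]
whose imaginary part is at least $2e^{-\pi\omega/\alpha}$. Since $\tau$ has period $2\pi\ii$, we have $|\tau(\alpha t)|\le1/2$ on the new line. The integral over that line has modulus at most
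\[
 \tfrac12\exp\big(2\pi^2/\alpha^2-2\pi\omega/\alpha\big)\le\tfrac12e^{-\pi\omega/\alpha}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $\varepsilon:=\alpha|I|/(2\sqrt{2\pi})$. Given an estimator $T$, consider the test that chooses $j=1$ when $|T|\ge\varepsilon$. By Lemma~\ref{lem:separation}, this test errs only if $|T-\theta_1^*|\ge\varepsilon$. Therefore
\[
 \sup_{P\in\mathcal P}\PP(|T-\theta_1^*|\ge\varepsilon)\ge\tfrac12\big(1-d_{\mathrm{TV}}(\mathbf P_0,\mathbf P_1)\big).
\]

For (a), choose
\[
 \alpha=\alpha_0\sqrt{\min(p,n)/n},\qquad\omega=\max\big(2\pi/\alpha,\,2\sqrt{\log n}\big),\qquad f(t)=\sin(\omega t),\qquad\lambda_0=\tfrac12 .
\]
Then $\kappa(\lambda)=e^{-\omega^2}\sinh(\lambda\omega^2)$, so $|\kappa(\lambda)|\le n^{-2}$ for $|\lambda|\le1/2$. Also $2n\alpha^2\le p/50$. Lemma~\ref{lem:tv} gives $d_{\mathrm{TV}}\to0$. Since $p\ge n/\log n$, we have $\omega\le C\sqrt{\log n}$. Lemma~\ref{lem:pole} and $\alpha\ge e^{-1/\alpha}$ now give $\varepsilon\ge\exp(-C\sqrt{\log n}/\alpha)$, which is the claimed bound.

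For (b), take $\alpha=\alpha_0$, $\lambda_0=n^{-a/3}$, and an integer $m>3/a$. Let $\tau_m$ be the orthogonal projection of $t\mapsto\tau(\alpha_0t)$ onto the polynomials of degree less than $m$, in $L^2([-1,1],e^{-t^2/2}dt)$. Let $f(t)$ be a positive multiple of $(\tau(\alpha_0t)-\tau_m(t))\one\{|t|\le1\}$, scaled so that $|f|\le1$. This function is odd. Since $\tau$ is not a polynomial, $I$ is a positive number depending only on $a$.

The Hermite coefficients of $f$ of degree less than $m$ vanish, so $|\kappa(\lambda)|\le|\lambda|^m$. Finally, $n\lambda_0^m\to0$ and $p\lambda_0^2\ge n^{1+a/3}$. Lemma~\ref{lem:tv} again gives $d_{\mathrm{TV}}\to0$. \qed

\appendix
\section{Proof of Theorem~\ref{thm:consistency}}\label{app:consistency}

We approximate $\theta^*$ by a polynomial in the law of the data, and estimate this polynomial without bias. In this appendix, constants may depend on $K$ and $\varepsilon$, but not on $n$ or $p$. We assume $\varepsilon<1$.

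Given functions $c_0(y),\dots,c_D(y)$, define \emph{tree kernels} recursively as the functions
\begin{equation}\label{eq:tree}
 V=c_d(y)\,Ax\prod_{l=1}^dx^\top V_l,\qquad0\le d\le D .
\end{equation}
Here $A$ is a deterministic matrix with $\norm{A}_{\op}\le1$, and $z=(x,y)$ is an observation called the root. The children $V_1,\dots,V_d$ are tree kernels, evaluated on disjoint groups of further independent observations.

\begin{lemma}[Polynomial approximation of the minimizer]\label{lem:poly}
There are functions with $\Norm{c_0}_{L^4}\le C$ and $|c_d|\le C$ for $d\ge1$, and at most $C$ tree kernels $V^{(k)}$, each with at most $C$ arguments, such that
\[
 \Big|\theta^*-\sum_k\E V^{(k)}\Big|_2\le\sqrt\varepsilon
\]
for every law satisfying Assumption~\ref{ass:general}. The kernels depend only on $L,\Lambda,K$ and $\varepsilon$.
\end{lemma}

\begin{proof}
For $0<h\le1$, let $L_h(y,t)$ be the average of $L(y,\cdot)$ over $[t-h,t+h]$. Then $0\le L_h-L\le2Kh$, and $\psi_h:=\partial_tL_h$ is $(2K/h)$-Lipschitz in $t$. The corresponding risk $R_h$ is convex, and its gradient is $\ell$-Lipschitz for some $\ell=\ell(K,h)\ge K$.

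Run gradient descent on $R_h$ from $\theta_0=0$ with step $1/\ell$. Each step is nonexpansive, and the standard estimate gives
\[
 R_h(\theta_k)-R_h(\theta^*)\le\frac{\ell K^2}{2k}.
\]
By the growth condition on $R$, we can choose $h$ and then $k$, depending only on $K$ and $\varepsilon$, so that $\norm{\theta_k-\theta^*}_2\le\sqrt\varepsilon/2$. The iterates $\theta_0,\dots,\theta_k$ have norm at most some constant $C_2$. Choose $a>0$ such that $\E e^{2a|x^\top\theta|}\le4$ whenever $\norm{\theta}_2\le C_2+1$.

Consider the space of continuous functions with $f(t)e^{-a|t|}\to0$ at infinity, normed by $\sup_t|f(t)|e^{-a|t|}$. By Bernstein's weighted approximation theorem \cite{Lubinsky}, polynomials are dense in it. The $(2K/h)$-Lipschitz functions vanishing at zero form a totally bounded subset. Hence, for each $\varepsilon'>0$, a fixed finite list of polynomials approximates all the functions $\psi_h(y,\cdot)-\psi_h(y,0)$ within $\varepsilon'$. Selecting the first suitable polynomial for each $y$ gives
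\[
 \Big|\psi_h(y,t)-\sum_{d=0}^Dc_d(y)t^d\Big|\le\varepsilon'e^{a|t|},
\]
with coefficients as in the statement.

Define $\theta_0'=0$ and
\[
 \theta'_{j+1}=(I_p-\Lambda/\ell)\theta_j'-\frac1\ell\sum_{d=0}^D\E\big[c_d(y)(x^\top\theta_j')^dx\big].
\]
On the ball of radius $C_2+1$, this step differs from the exact gradient step by at most $4K\varepsilon'/\ell\le4\varepsilon'$. Take $\varepsilon'=\sqrt\varepsilon/(8k)$. By induction and nonexpansiveness, $\norm{\theta_j'-\theta_j}_2\le4j\varepsilon'\le\sqrt\varepsilon/2$ for $j\le k$. Expanding the recursion writes $\theta_k'$ as a sum of expectations of tree kernels, whose number and sizes are bounded in terms of $k$ and $D$.
\end{proof}

For a subset $S$ of the arguments of a tree kernel $V$, let $V_S$ be the conditional expectation of $V$ given these arguments.

\begin{lemma}[Partial expectations of tree kernels]\label{lem:tree}
For every tree kernel in Lemma~\ref{lem:poly} and every unit vector $e$, we have $|e^\top V_\emptyset|\le C$ and
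\[
 \E(e^\top V_S)^2\le Cp^{|S|-1},\qquad S\ne\emptyset .
\]
\end{lemma}

\begin{proof}
We use induction on \eqref{eq:tree}. Let $S_l$ be the part of $S$ that belongs to $V_l$. If $S_l=\emptyset$, then $(V_l)_{S_l}$ is a bounded deterministic vector. Put
\[
 \phi(z):=c_d(y)\,e^\top Ax\prod_{l:\,S_l=\emptyset}x^\top(V_l)_\emptyset .
\]
This function is bounded in $L^2$, and in every fixed $L^k$ if $d\ge1$. Number the remaining children $1,\dots,j$, and let $M_l$ be the second-moment matrix of $(V_l)_{S_l}$. By induction, $\norm{M_l}_{\op}\le Cp^{|S_l|-1}$.

If the root belongs to $S$, then
\[
 \E(e^\top V_S)^2=\E\Big[\phi(z)^2\prod_{l\le j}x^\top M_lx\Big]\le C\prod_{l\le j}p^{|S_l|}=Cp^{|S|-1}.
\]
Otherwise, with $z'$ an independent copy of $z$,
\[
 \E(e^\top V_S)^2=\E\Big[\phi(z)\phi(z')\prod_{l\le j}x^\top M_lx'\Big].
\]
If $j=0$, then $S=\emptyset$ and this is bounded. If $j=1$, it is at most $\norm{\E[\phi(z)x]}_2^2\norm{M_1}_{\op}\le Cp^{|S|-1}$. If $j\ge2$, conditioning on $x'$ gives $\Norm{x^\top M_lx'}_{L^k}\le C\sqrt p\,\norm{M_l}_{\op}$ for fixed $k$. H\"older's inequality then gives the bound $Cp^{j/2}p^{|S|-j}\le Cp^{|S|-1}$.
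\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consistency}]
Let $U^{(k)}$ be the average of $V^{(k)}$ over all ordered tuples of distinct sample points, and set $\check\theta:=\sum_kU^{(k)}$. Lemma~\ref{lem:poly} gives $\norm{\E\check\theta-\theta^*}_2^2\le\varepsilon$. Hoeffding's variance formula \cite{Hoeffding}, applied to the symmetrized kernel, and Lemma~\ref{lem:tree} give
\[
 \Var(u^\top U^{(k)})\le C\sum_{S\ne\emptyset}n^{-|S|}\,\E\big(u^\top V^{(k)}_S\big)^2\le\frac Cn\sum_{S\ne\emptyset}\Big(\frac pn\Big)^{|S|-1}.
\]
The number and sizes of the kernels are bounded, so the theorem holds for a large enough $m=m(K,\varepsilon)$.
\end{proof}

\end{document}
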